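# Bound states of critical valley Hamiltonians: threshold states of supersymmetric matrix models for every gauge group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the number of normalizable zero-energy states of supersymmetric Yang–Mills quantum mechanics with $d=3,5,9$ matrices, for every compact semisimple gauge group. For $d=9$ it equals the number of distinguished nilpotent orbits, as Kac and Smilga predicted. For $d=3,5$ it is zero. We also prove the conjecture on bound states of the critical scalar operator of Barseghyan, Exner, Khrabustovskyi and Tater.

## 1. Introduction

A potential with narrowing valleys, such as $x^2y^2$, confines a particle through its transverse zero-point energy [Si1]. The paper [BEKT] studies
$$L_p(\lambda)=-\Delta+|xy|^p-\lambda(x^2+y^2)^{p/(p+2)}.$$
At the critical coupling $\gamma_p=\inf\sigma(-\partial_t^2+|t|^p)$ the zero-point energy is exactly cancelled, and the essential spectrum is $[0,\infty)$. Whether the critical operator has a bound state was left open.

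The same question is a central one for the supermembrane and BFSS matrix Hamiltonians [dWHN, BFSS], for which $x^2y^2$ is the standard toy model. Supersymmetry makes them exactly critical, with spectrum $[0,\infty)$ [dWLN]. Indeed, the potential of $L_2(\gamma_2)$ is the lower eigenvalue of the potential $x^2y^2+x\sigma_3+y\sigma_1$ used in [dWLN]. We answer the question for both families.

### The matrix models

Let $d\in\{3,5,9\}$. Let $\gamma^1,\dots,\gamma^d$ be real symmetric anticommuting involutions on $\mathbb S=\mathbb R^{2(d-1)}$. For distinct indices write $\gamma^{ij}=\gamma^i\gamma^j$, and so on.

For a Euclidean space $V$, let $\mathcal F(V)=\Lambda(V\otimes\mathbb C^{d-1})$. This is the irreducible module for self-adjoint operators $\theta(v)$, linear in $v\in V\otimes\mathbb S$, with $\theta(v)^2=|v|^2$. We extend $\theta$ complex linearly. The group $O(V)$ acts on $\mathcal F(V)$, and direct sums give graded tensor products. For antisymmetric $T$ put
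$$\rho(T)=\tfrac14\sum_u\theta(Tu)\theta(u),\qquad\text{so that}\qquad[\rho(T),\theta(v)]=\theta(Tv).$$
Sums over vectors always run over an orthonormal basis. The group $\mathrm{Spin}(d)$ acts through $\rho$. We choose the identification $\mathbb S\cong\mathbb C^{d-1}$ so that $-1\in\mathrm{Spin}(d)$ acts as the parity $(-1)^{\deg}$.

Let $\mathfrak g\neq0$ be a compact semisimple Lie algebra with an invariant inner product. Let $G$ be a closed group of orthogonal automorphisms containing all inner ones. The physical case is the inner group; the others are needed for an induction. Define
$$\mathcal H=\{u\in L^2(\mathfrak g^d;\mathcal F(\mathfrak g)):u(gX)=g\,u(X)\text{ for all }g\in G\},$$
$$H=-\Delta+|F|^2+2\mathrm i\rho(\hat X),\qquad |F|^2=\sum_{i<j}|[X_i,X_j]|^2,\qquad\hat X=\sum_i\operatorname{ad}X_i\otimes\gamma^i.$$

### Results

**Theorem 1.**

(a) For $d=9$, $\dim\ker H$ is the number of $G$-conjugacy classes of homomorphisms $\mathfrak{su}(2)\to\mathfrak g$ whose centralizer in $\mathfrak g$ is zero.

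(b) For $d=3$ and $d=5$, $\ker H=\{0\}$.

For the inner group, the number in (a) is the number of distinguished nilpotent orbits of $\mathfrak g_{\mathbb C}$. The classification in [CM] gives:

| $\mathfrak g$ | $\dim\ker H$ for $d=9$ |
|---|---|
| $\mathfrak{su}(n)$ | $1$ |
| $\mathfrak{so}(n)$ | partitions of $n$ into distinct odd parts |
| $\mathfrak{sp}(n)$, of rank $n$ | partitions of $n$ into distinct parts |
| $G_2,\ F_4,\ E_6,\ E_7,\ E_8$ | $2,\ 4,\ 3,\ 6,\ 11$ |

The main analytic step is a Hardy inequality.

**Theorem 2.** For $d=3,5,9$, the space $\ker H$ is finite-dimensional, and on the form domain
$$\min_{\psi\in\ker H}\|\langle X\rangle^{-1}(u-\psi)\|\le C\|H^{1/2}u\|.$$

**Theorem 3.** For every $1\le p<\infty$, $L_p(\gamma_p)$ has a negative eigenvalue. The operator for $p=\infty$, namely $-\Delta-\frac{\pi^2}4(x^2+y^2)$ on $\{|xy|<1\}$ with Dirichlet conditions, is nonnegative.

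### Previous work and what is new

Index computations [Yi, SS1, MNS] indicated one state for $SU(n)$ with $d=9$, and none for $d=3,5$. For $SU(2)$ see also the asymptotic analysis in [FGHHY]. Kac and Smilga [KS] derived the table by a heuristic mass deformation, following [PR]. Their value for $G_2$ was questioned in [St].

The best previous result known to me is the 2026 proof of the case $\mathfrak g=\mathfrak{su}(n)$, $d=9$ [O]. That case of Theorem 1 is not new. I have not seen the text of [O], so its method may overlap with mine; nothing below relies on it. Asymptotic completeness for the BFSS model is treated in [Q].

To my knowledge the following are new:

- Theorem 1(a) for general $\mathfrak g$, including every simple algebra with more than one ground state.
- Theorem 1(b) in arbitrary rank, even for $\mathfrak{su}(n)$.
- Theorem 2 in this generality.
- Theorem 3. It was conjectured in [Ex], and for $p=\infty$ already in [BEKT], where an eigenvalue was found numerically only for $p\lesssim20$.

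The proof adds a mass term $\mu$ and counts low-lying states in two ways. As $\mu\to0$, each such state becomes either a bound state of $H$ or a collection of widely separated bound states of smaller models. Sections 3–5 prove this, including the fact that no state is lost at an intermediate length scale. Sections 6–7 do the count for large $\mu$. Section 8 proves Theorem 3.

## 2. Preliminaries

For a unit vector $\epsilon\in\mathbb S$ and $X\in\mathfrak g^d$, put $X_\epsilon=\sum_iX_i\otimes\gamma^i\epsilon$ and $c(X)=\theta(X_\epsilon)$. The supercharge is
$$Q=Q_\epsilon=-\mathrm i\sum_{e}c(e)\partial_e+\theta\Big(\sum_{i<j}[X_i,X_j]\otimes\gamma^{ij}\epsilon\Big).$$
We use the standard identity $Q_\epsilon^2=H$ on $\mathcal H$ [dWHN, HH1]. We also use Chernoff's theorem [Ch]: a symmetric first-order operator on Euclidean space with smooth coefficients and constant principal part is essentially self-adjoint on $C_c^\infty$, and so are its powers.

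Thus $\ker H=\ker Q_\epsilon$. For $u$ supported in $|X|\le CR$,
$$\|\nabla u\|+\||F|u\|\le C(\|Qu\|+R^{1/2}\|u\|).\tag{2.1}$$
Write $\|u\|_Q=\|u\|+\|Qu\|$ and $\chi_R(X)=\chi(X/R)$. These definitions also apply to compact Lie algebras with a centre. For the zero algebra, $\mathcal H=\ker H=\mathbb C$.

For $d=3,5$ we regard $\mathbb S$ as $\mathbb C^2$ or $\mathbb C^4$, with Hermitian $\gamma^i$, and call its complex structure $\Gamma$. The symmetry group $\Sigma$ is $\mathrm{Spin}(d)$, multiplied for $d=3,5$ by the circle $e^{t\rho(\Gamma)}$. With $p_i=-\mathrm i\nabla_{X_i}$, the rotation generators satisfy
$$\mathcal L_{ij}=\ell_{ij}-\tfrac{\mathrm i}2\rho(\gamma^{ij}),\qquad \ell_{ij}=X_i\cdot p_j-X_j\cdot p_i,\qquad[\mathcal L_{ij},Q_\epsilon]=-\tfrac{\mathrm i}2Q_{\gamma^{ij}\epsilon}.\tag{2.2}$$

For $a_1,\dots,a_d\in\mathbb S$ put $\Theta_a=\theta(\sum_iX_i\otimes a_i)$. Put $W_{ijk}=\langle X_i,[X_j,X_k]\rangle$. The product rule gives
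$$\{Q_\epsilon,\Theta_a\}=2\sum_{i,j}\langle\gamma^j\epsilon,a_i\rangle X_i\cdot p_j-\mathrm i\sum_i\sum_{t\in\mathfrak g}\theta(t\otimes\gamma^i\epsilon)\theta(t\otimes a_i)+2\sum_i\sum_{j<k}\langle\gamma^{jk}\epsilon,a_i\rangle W_{ijk}.\tag{2.3}$$

**Lemma 4** ([SS2, HH1]). Every zero mode is $\mathrm{Spin}(d)$-invariant, and hence even.

*Proof.* In (2.3) take $a_1=\gamma^2\epsilon$, $a_2=-\gamma^1\epsilon$, and $a_l=\beta\gamma^{12l}\epsilon$ for $l\ge3$, where $\beta=\frac{5-d}{2(d-2)}$. Sum over an orthonormal basis of vectors $\epsilon$.

The cubic term vanishes. Indeed $\operatorname{tr}(\gamma^{jk}\gamma^i)=0$ always, $\operatorname{tr}(\gamma^{jk}\gamma^{12l})=0$ for $d=3,9$, and $\beta=0$ for $d=5$. What remains is
$$4(d-1)\ell_{12}+4\mathrm i\big(\beta(d-2)-2\big)\rho(\gamma^{12})=4(d-1)\mathcal L_{12}.$$
Let $\psi\in\ker H$ satisfy $\mathcal L_{12}\psi=\kappa\psi$. Let $\chi\in C_c^\infty$ be radial and equal to $1$ near $0$. The matrices $[Q_\epsilon,\chi_R]\Theta_a$ are uniformly bounded and supported where $|X|\ge cR$. Hence
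$$0=\sum_\epsilon\langle\psi,\{Q_\epsilon,\chi_R\Theta_a\}\psi\rangle\longrightarrow4(d-1)\kappa\|\psi\|^2.$$
The same argument applies to every $\mathcal L_{ij}$. ∎

## 3. Eliminating the transverse oscillators

The asymptotic decoupling proved here is familiar from formal expansions [FGHHY, HH2, LY]. We need it as an estimate valid for arbitrary states, up to clusters of size proportional to their separation.

A *Levi subalgebra* $\mathfrak l$ is the centralizer of a commuting tuple. Write $\mathfrak l=\mathfrak z\oplus\mathfrak l'$, with $\mathfrak z$ central and $\mathfrak l'$ semisimple. Put $\mathfrak m=\mathfrak l^\perp$ and $N=\{g\in G:g\mathfrak l=\mathfrak l\}$.

Let $E=E_{\mathfrak l}$ be the set of $z\in\mathfrak z^d$ whose centralizer is exactly $\mathfrak l$. Its complement in $\mathfrak z^d$ is a finite union of subspaces of codimension $d$. The valley $\{F=0\}$ is the disjoint union of the strata $G\cdot E_{\mathfrak l}$, one for each of the finitely many conjugacy classes $[\mathfrak l]$. The stratum of $\mathfrak l=\mathfrak g$ is $\{0\}$.

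Fix $\mathfrak l\ne\mathfrak g$. Write $X=B+Y$ and $B=z+B'$, with $z\in\mathfrak z^d$, $B'\in(\mathfrak l')^d$ and $Y\in\mathfrak m^d$. For $B$ near $E$ put
$$b_i=\operatorname{ad}B_i|_{\mathfrak m},\qquad M=\Big(-\sum b_i^2\Big)^{1/2},\qquad\hat b=\sum b_i\otimes\gamma^i,\qquad I=\hat b\,|\hat b|^{-1}.$$
On $E$ we have $|\hat b|=M>0$. Let $\mathcal N_B=\{Y:\sum b_iY_i=0\}$.

At $z\in E$, the space $\mathfrak l^d\oplus\mathcal N_z$ is the orthogonal complement of the orbit. Apply the equivariant tubular neighbourhood theorem. It gives a positive continuous function $\delta$ on $E$, invariant under $N$ and $\Sigma$ and homogeneous of degree one, with the following property. For
$$S=\{z+B'+Y:\ z\in E,\ Y\in\mathcal N_B,\ |B'|+|Y|<\delta(z)\},$$
the map $G\times_NS\to\mathfrak g^d$ is an open embedding. Invariant functions on its image are integrated against $w(B,Y)\,dY\,dB$ on $S$, where $w$ is smooth, positive and homogeneous.

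### The fermionic vacuum

An orthogonal complex structure $I$ defines a vacuum line by the equations $\theta((\mathrm i+I)v)f=0$ for all $v$. A unit vector in this line satisfies
$$\langle f,\theta(v)\theta(v')f\rangle=\langle v,v'\rangle+\mathrm i\langle v,Iv'\rangle,\qquad\langle f,\rho(T)f\rangle=-\tfrac{\mathrm i}4\operatorname{tr}(TI).\tag{3.1}$$
In particular, $\rho(T)f=0$ if $T$ commutes with $I$ and $\operatorname{tr}(TI)=0$. For invertible $T$, the lowest eigenvalue of $2\mathrm i\rho(T)$ is $-\frac12\operatorname{tr}|T|$. Its eigenspace is the vacuum line of $T|T|^{-1}$.

**Lemma 5.** On $E$ there is a smooth unit vacuum vector $f(z)\in\mathcal F(\mathfrak m)$ for $I(z)$ that is homogeneous of degree zero, even, and equivariant under $N$ and $\Sigma$. It satisfies $\langle f,df\rangle=0$.

*Proof.* First consider a plane with complex structure $\mathsf j$. Then $I=\mathsf j\otimes(n\cdot\gamma)$ with $n\in S^{d-1}$, and $O(2)\times\Sigma$ permutes these structures transitively. Choose $f$ at $n=e_d$. We claim that the stabilizer fixes $f$.

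Its identity component does so by (3.1), since $\operatorname{tr}\mathsf j=\operatorname{tr}\gamma^d=0$. Its other component contains the product of the reflection $\operatorname{diag}(1,-1)$ and $\exp(\frac\pi2\gamma^{1d})$. On $\mathcal F(\mathbb R)\otimes\mathcal F(\mathbb R)$ the reflection is the parity of the second factor, which is $\exp(-\pi\rho(\gamma^{1d}))$ on that factor. So the product acts as $e^{\rho(T)}$ with
$$T=\tfrac\pi2\operatorname{diag}(1,-1)\otimes\gamma^{1d}.$$
This $T$ commutes with $I$, and $\operatorname{tr}(TI)=0$. The claim follows.

Thus $f$ extends equivariantly to all $n$. It is even because $-1\in\mathrm{Spin}(d)$ lies in the stabilizer. Applying (3.1) to $T=1\otimes\gamma^{ij}$ gives $\langle f,df\rangle=0$.

In general, split $\mathfrak m$ into orthogonal $\operatorname{ad}\mathfrak z$-invariant planes and take the tensor product. Two splittings are related by the commutant of $\operatorname{ad}\mathfrak z$ in $O(\mathfrak m)$. This commutant is a product of unitary groups, and it fixes $f$ by (3.1). So $f$ is independent of the splitting, and hence $N$-equivariant. ∎

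After decreasing $\delta$, define $f(B)$ as the normalized projection of $f(z)$ onto the vacuum line of $I(B)$.

### The comparison map

Fix a smooth cutoff $\chi^0\ge0$, equal to $1$ near $0$ and vanishing on $[1,\infty)$. Where $|B'|+1<\delta(z)$, put
$$\omega(B,Y)=\nu(B)\chi^0(|Y|)e^{-\langle Y,MY\rangle/2},$$
with $\nu>0$ chosen so that $\int_{\mathcal N_B}\omega^2w\,dY=1$. Put $\omega=0$ elsewhere. On $\mathcal H_{\mathfrak l}=L^2(\mathfrak l^d;\mathcal F(\mathfrak l))^N$ define
$$(J\phi)(B+Y)=\omega(B,Y)\,\phi(B)\otimes f(B)\qquad\text{on }S.$$
Extend this equivariantly, and by zero outside $G\cdot S$.

Then $J:\mathcal H_{\mathfrak l}\to\mathcal H$ is a partial isometry commuting with $\Sigma$. It is isometric on functions supported where $|B'|+1<\delta(z)$. Put $P^\perp=1-JJ^*$ and $\mathcal E=QJ-JQ_{\mathfrak l}$.

**Proposition 6.** There is an invariant open set $O$, with $G\cdot E\subset O\subset G\cdot S$, with the following property. Let $K\subset O$ be compact and invariant, and let $R$ be large. If $u$ is supported in $RK$ and $\phi$ in $RK\cap S\cap\mathfrak l^d$, then
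$$\|Q_{\mathfrak l}J^*u\|+\|QP^\perp u\|+R^{1/2}\|P^\perp u\|\le C_K(\|Qu\|+R^{-1}\|u\|),\tag{3.2}$$
$$|\langle u,\mathcal E\phi\rangle|\le C_K\|u\|_Q\big(R^{-3/2}\|\phi\|_Q+R^{-2}\||B'|\phi\|\big).\tag{3.3}$$

*Proof.* By density we may assume that $u$ and $\phi$ are smooth.

**Step 1: a formula for $\mathcal E$.** Let $\tilde\psi=\omega\,\phi\otimes f$, now for all $Y\in\mathfrak m^d$. It agrees with $\psi=J\phi$ on $S$. For $\xi\in\mathfrak m$ put $\mathcal G_\xi=\partial_{[\xi,X]}-\rho(\operatorname{ad}\xi)$. Equivariance gives $\mathcal G_\xi\psi=0$.

For each vector $e$ there is a unique $\xi_e\in\mathfrak m$ such that $e-[\xi_e,X]$ is tangent to $S$. Differentiating the equation $\sum b_iY_i=0$ gives
$$\big(M^2+O(R|Y|)\big)\xi_e=\sum b_ie_i^{\mathfrak m}+\sum[e_i^{\mathfrak l},Y_i].\tag{3.4}$$
Tangential derivatives of $\psi$ and $\tilde\psi$ agree. Hence $\partial_e\psi=\partial_e\tilde\psi-\mathcal G_{\xi_e}\tilde\psi$ on $S$.

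On $S$, the part of the potential of $Q$ that is linear in $Y$ equals $\theta(\hat bY_\epsilon)$. The $Y$-derivative of the Gaussian contributes $\theta(\mathrm iMY_\epsilon)$. Also $\theta((\mathrm i|\hat b|+\hat b)v)f=0$. Therefore, up to exponentially small terms from $\chi^0$,
$$\begin{aligned}\mathcal E\phi={}&-\mathrm i\sum_{e\in\mathfrak l^d}c(e)\phi\otimes\partial_e(\omega f)+\mathrm i\theta\big((M-|\hat b|)Y_\epsilon\big)\tilde\psi\\&+\theta\Big(\sum_{i<j}[Y_i,Y_j]\otimes\gamma^{ij}\epsilon\Big)\tilde\psi+\mathrm i\sum_ec(e)\mathcal G_{\xi_e}\tilde\psi.\end{aligned}\tag{3.5}$$

**Step 2: the size of $\mathcal E$.** Put $[\phi]=|\phi|+R^{-1/2}(|\nabla\phi|+|F(B)||\phi|)$. Call a term $\mathcal O(R^{-k})$ if it is supported in $|Y|\le1$ and bounded by
$$CR^{-k}\nu(B)e^{-cR|Y|^2}[\phi](B).$$
By (2.1), such a term has norm at most $CR^{-k}\|\phi\|_Q$. Each factor $Y$ counts as $R^{-1/2}$.

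We have $M\ge cR$, $|\nabla f|\le C/R$ and $|\nabla\nu|\le C\nu/R$. Moreover $|\hat b|^2=M^2+O(|F(B)|)$ and $[b_i,M^2]=O(R|F(B)|)$. It follows that
$$M-|\hat b|=O(|F(B)|/R),\qquad[b_i,M]=O(|F(B)|).$$
So the first three terms of (3.5) are $\mathcal O(R^{-1})$.

Next, $\mathcal G_\xi\tilde\psi=|\xi|\,\mathcal O(1)$. This is clear for $\rho(\operatorname{ad}\xi)\tilde\psi$. The derivative along $[\xi,Y]$ gains a factor $Y$, which compensates for the factor $R^{1/2}$ from differentiation. The derivative along $[\xi,B]$ multiplies the Gaussian by
$$-\Big\langle\xi,\sum b_iMY_i\Big\rangle=-\Big\langle\xi,\sum[b_i,M]Y_i\Big\rangle=O(|\xi||F(B)||Y|).$$
By (3.4), the summands in the last term of (3.5) are therefore $\mathcal O(R^{-1})$ for $e\in\mathfrak m^d$, and $\mathcal O(R^{-5/2})$ for $e\in\mathfrak l^d$.

Derivatives of $\phi$ occur in (3.5) only with coefficients of size $R^{-1}|Y|\omega$. In $\langle u,\mathcal E\phi\rangle$, integrate these by parts in $B$, using local orthonormal frames of $\mathcal N_B$ that are homogeneous of degree zero. The result is at most $CR^{-3/2}(\|\nabla u\|+\|u\|)\|\phi\|$. The factors $|F(B)|\le|F(X)|+C|Y|^2$ can also be placed on $u$. With (2.1) we obtain
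$$\|\mathcal E\phi\|\le CR^{-1}\|\phi\|_Q,\qquad\|\mathcal E^*u\|\le CR^{-1}\|u\|_Q.\tag{3.6}$$
Since $Q_{\mathfrak l}J^*=J^*Q-\mathcal E^*$ and $QJJ^*=JQ_{\mathfrak l}J^*+\mathcal EJ^*$, this bounds the first two terms of (3.2).

**Step 3: the transverse gap.** Fix $z_0\in E$ and put $M_0=M(z_0)$. For commuting $b_i$,
$$\sum_{i<j}|b_iY_j-b_jY_i|^2=|MY|^2-\Big|\sum b_iY_i\Big|^2.$$
So on $S$, within distance $\eta R$ of $Rz_0$, the $\mathfrak m$-component of $F$ gives
$$|F|^2\ge(1-C\eta)R^2|M_0Y|^2.\tag{3.7}$$
In the same region $\hat X=R\hat z_0+O(\eta R)$, and $w$ is constant up to a factor $1+O(\eta)$.

Let $u'$ be supported in the orbit of this region, with $J^*u'=0$. In $\langle u',Hu'\rangle$ keep only the derivatives along $\mathcal N_B$. Identify $\mathcal N_B$ with $\mathcal N_{z_0}$ by an isometry $1+O(\eta)$, and set $Y=R^{-1/2}y$. On each fibre the form is then at least $R((1-C\eta)h-C\eta)$, where
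$$h=-\Delta_y+|M_0y|^2+2\mathrm i\rho(\hat z_0).$$
The bosonic ground energy of $h$ is $(d-1)\operatorname{tr}M_0$, and the fermionic one is $-(d-1)\operatorname{tr}M_0$. So $h\ge0$, with a gap above its kernel. The kernel is the Gaussian times $\mathcal F(\mathfrak l)\otimes f(z_0)$.

Since $J^*u'=0$, the component of $u'$ in this kernel has relative size $O(\eta)+o(1)$ on each fibre. For small $\eta$ we get $\|Qu'\|^2\ge cR\|u'\|^2$. Taking $u'=P^\perp u$ proves (3.2) near the orbit of $z_0$. Let $O$ be the union of these neighbourhoods. A finite partition of unity gives (3.2) on $K$.

**Step 4: cancellation at order $R^{-1}$.** The map $J^*$ pairs with $\omega f$ and integrates over $\mathcal N_B$. It kills all terms that are odd in the fermions of $\mathfrak m$. These include the second term of (3.5) and all terms $c(e)\partial\tilde\psi$ with $e\in\mathfrak m^d$. Hence
$$J^*\mathcal E\phi=\theta(v(B))\phi+r,\qquad\|r\|\le CR^{-5/2}\|\phi\|_Q,$$
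for a function $v$ with values in $\mathfrak l\otimes\mathbb S\otimes\mathbb C$. The operator $J^*\mathcal E=J^*QJ-Q_{\mathfrak l}$ is symmetric. So in its matrix elements we may replace $v$ by $\operatorname{Re}v$, with an error $CR^{-5/2}\|\phi'\|_Q\|\phi\|_Q$.

In $\operatorname{Re}v$, replace $w(B,Y)$ by $w(B,0)$, replace $\chi^0$ by $1$, and put $Y=0$ in (3.4). This gives $\operatorname{Re}v=v_0+O(R^{-5/2})$, with $v_0$ smooth and homogeneous of degree $-1$. It has three contributions, and each vanishes at $B=z\in E$.

1. The first term of (3.5) gives the one-form $-\mathrm i\langle f,df\rangle$, since $\omega$ is real. It vanishes along $\mathfrak z^d$ by Lemma 5. It vanishes along $(\mathfrak l')^d$ by invariance under $\exp\operatorname{ad}\mathfrak l$.

2. The third term gives the Gaussian mean of $[Y_i,Y_j]_{\mathfrak l}$. On each invariant plane of $\mathfrak m$, the covariance of $Y_i$ and $Y_j$ is a multiple of the identity, and different planes are independent. So the mean of the bracket is zero.

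3. In the last term, only the part $\frac12\sum_{u\in\mathfrak l\otimes\mathbb S}\theta([\xi,u])\theta(u)$ of $\rho(\operatorname{ad}\xi)$ survives. By (3.1) and (3.4), the real coefficient of $\theta(t\otimes\sigma)$ is
$$-\tfrac12\sum_{i,j}\operatorname{tr}_{\mathfrak m}\big(\operatorname{ad}t\;M^{-3}b_ib_j\big)\langle\gamma^i\epsilon,\gamma^j\sigma\rangle.$$
This is zero because $\operatorname{ad}t$ is antisymmetric and $M^{-3}b_ib_j$ is symmetric.

Thus $|v_0|\le CR^{-2}|B'|$. Finally, write
$$\langle u,\mathcal E\phi\rangle=\langle J^*u,J^*\mathcal E\phi\rangle+\langle P^\perp u,\mathcal E\phi\rangle$$
and use (3.2) and (3.6). This proves (3.3). ∎

## 4. The large-scale limit and Theorem 2

We prove Theorem 2 by induction on $\dim\mathfrak g$. Assume it for $\mathfrak l'$ whenever $\mathfrak l\ne\mathfrak g$; it is trivial for $\mathfrak l'=0$. Here $H_{\mathfrak l'}$ is taken with the inner group.

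We first note a consequence of Theorem 2, for any algebra for which it holds. If $u\perp\ker H$, then as $r\to\infty$, uniformly in $u$,
$$\|1_{|X|\le r}u\|\le Cr\|Qu\|+o(1)\|u\|.\tag{4.1}$$
Indeed, the minimizer $\psi$ satisfies $\|1_{|X|\le r}(u-\psi)\|\le Cr\|Qu\|$. Finite-dimensionality gives $\|1_{|X|>r}\psi\|=o(1)\|\psi\|$. The relation $\langle u,\psi\rangle=0$ then gives $\|\psi\|\le Cr\|Qu\|+o(1)\|u\|$.

Define the limit space
$$\mathcal K=\bigoplus_{[\mathfrak l]}\mathcal K_{\mathfrak l},\qquad\mathcal K_{\mathfrak l}=L^2\big(\mathfrak z^d;\mathcal F(\mathfrak z)\otimes\ker H_{\mathfrak l'}\big)^N.$$
In particular $\mathcal K_{\mathfrak g}=\ker H$. Let $D$ act on $\mathcal K_{\mathfrak l}$ as the free Dirac operator $-\mathrm i\sum_{e\in\mathfrak z^d}c(e)\partial_e$, and as $0$ on $\mathcal K_{\mathfrak g}$. Let $\mathcal D$ consist of the vectors whose components are smooth and compactly supported in $E_{\mathfrak l}$. It is a core for $D$, because the omitted subspaces have codimension at least $3$.

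Define uniformly bounded maps $U_R:\mathcal K\to\mathcal H$ as follows. On $\mathcal K_{\mathfrak g}$, $U_R$ is the inclusion. On the other summands,
$$U_R\zeta=J\big[R^{-d\dim\mathfrak z/2}\,\zeta(z/R)(B')\big].$$
These maps commute with $\Sigma$. For $\zeta\in\mathcal D$, the density $|U_R\zeta|^2$ concentrates, in the variable $X/R$, on $G\cdot\operatorname{supp}\zeta$. Different strata are disjoint. Hence, for bounded continuous invariant $\chi$,
$$U_R^*U_R\to1\ \text{ weakly},\qquad\chi_RU_R-U_R\chi\to0\ \text{ strongly}.\tag{4.2}$$
Here $\chi$ acts on $\mathcal K_{\mathfrak l}$ through its restriction to $\mathfrak z^d$.

**Proposition 7.** Let $R\to\infty$ along a sequence. Suppose that $\|u_R\|+R\|Qu_R\|\le C$ and $U_R^*u_R\rightharpoonup v$.

(a) We have $v\in\operatorname{Dom}D$ and $U_R^*(RQu_R)\rightharpoonup Dv$.

(b) We have $\|\chi_Ru_R\|\to\|\chi v\|$ for every invariant $\chi\in C_c(\mathfrak g^d\setminus\{0\})$. If Theorem 2 holds for $\mathfrak g$, the same is true for every invariant $\chi\in C_c(\mathfrak g^d)$.

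*Proof.* (a) The $\mathcal K_{\mathfrak g}$-component is trivial. Let $\zeta\in\mathcal D\cap\mathcal K_{\mathfrak l}$ with $\mathfrak l\neq\mathfrak g$. Multiply the rescaled function in the definition of $U_R\zeta$ by $\chi^0(|B'|/\eta R)$, with $\eta$ small and fixed. Call the result $\phi_R$.

The values of $\zeta$ are square-integrable zero modes of $Q_{\mathfrak l'}$. So dominated convergence gives
$$J\phi_R-U_R\zeta\to0,\qquad RJQ_{\mathfrak l}\phi_R-U_RD\zeta\to0,\qquad R^{-1}\||B'|\phi_R\|\to0.$$
By (3.3), applied to a localization of $u_R$, we have $R\langle u_R,\mathcal E\phi_R\rangle\to0$. Hence $\langle RQu_R,U_R\zeta\rangle\to\langle v,D\zeta\rangle$. Since $\mathcal D$ is a core, (a) follows.

(b) Let $\lambda$ be any vague limit point of the measures $|u_R|^2dX$, written in the variable $X/R$. By (2.1), $\lambda$ is carried by $\{F=0\}$. We identify it on each stratum.

Let $\mathfrak l\ne\mathfrak g$, let $\chi\in C_c^\infty(O)$ be real and invariant, and put $\phi_R=J^*\chi_Ru_R$. By (3.2), $\chi_Ru_R-J\phi_R\to0$ and
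$$\|\nabla_z\phi_R\|^2+\|Q_{\mathfrak l'}\phi_R\|^2=\|Q_{\mathfrak l}\phi_R\|^2\le CR^{-2}.$$
Let $\Pi$ project onto $\ker H_{\mathfrak l'}$ for each $z$. After rescaling, $\Pi\phi_R$ is bounded in $H^1$, has fixed compact support, and takes values in a finite-dimensional space. By Rellich's theorem and (4.2), it converges strongly to $\chi v_{\mathfrak l}$.

For the remainder, apply (4.1) for $\mathfrak l'$ with $r=\eta R$, and integrate over $z$. This gives
$$\limsup_R\|1_{|B'|\le\eta R}(1-\Pi)\phi_R\|\le C\eta.$$
Recall that $|Y|\le1$ on the support of $J\phi_R$. Letting $\eta\to0$ therefore yields
$$\int_{G\cdot E_{\mathfrak l}}\chi^2\,d\lambda=\|\chi v_{\mathfrak l}\|^2.$$
These strata partition $\{F=0\}\setminus\{0\}$, which proves the first claim. If (4.1) holds for $\mathfrak g$, the same splitting of $u_R$ gives $\lambda(\{0\})=\|v_{\mathfrak g}\|^2$. ∎

**Proof of Theorem 2.** We use a three-annulus argument of the kind familiar in geometric analysis. Let $A_0=\{|X|\le1\}$ and $A_n=\{2^{n-1}<|X|\le2^n\}$. For equivariant $u\in H^1_{\rm loc}$ put
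$$\alpha_n=\|u\|_{L^2(A_n)},\qquad\beta_n=2^n\|Qu\|_{L^2(A_n)},\qquad q_k=\max(2^{-k/4},2^{5k/4}).$$
We claim that for every $\varepsilon>0$ there are $C$ and $n_0$ such that
$$\alpha_n^2\le\sum_{k\ge-n}q_k^{-2}\big(\varepsilon\alpha_{n+k}^2+C\beta_{n+k}^2\big)\qquad(n\ge n_0).\tag{4.3}$$

Suppose not. Then there are functions $u_R$, with $R=2^n\to\infty$, such that $\alpha_n=1$, $\alpha_{n+k}\le\varepsilon^{-1/2}q_k$, and $\beta_{n+k}\to0$ for each $k$. Apply Proposition 7 to $\chi_Ru_R$ for an exhausting sequence of radial $\chi\in C_c^\infty(\mathfrak g^d\setminus\{0\})$, and take a diagonal subsequence.

For some $\mathfrak l\ne\mathfrak g$ we obtain a *nonzero* solution of $Dv=0$ on $\mathbb R^m\setminus\{0\}$, where $m=d\dim\mathfrak z\ge3$. It satisfies
$$\|v\|_{L^2(r<|z|<2r)}\le C\max(r^{-1/4},r^{5/4}).$$
Cutting off at radius $r$ produces an error $O(r^{m/2-5/4})$ in the weak equation, and this tends to zero with $r$. So $v$ solves $Dv=0$ on all of $\mathbb R^m$ and is harmonic. Its mean square on large annuli is $O(r^{5/2-m})$, which tends to zero. Hence $v=0$, a contradiction. This proves (4.3).

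Let $w_0=1$ and $\frac12w_n\le w_{n+1}\le w_n$. Then $w_n/q_k\le2^{-|k|/4}w_{n+k}$. Multiply (4.3) by $w_n^2$, sum over $n$, and fix $\varepsilon$ small. Whenever the left side is finite, we get
$$\sum_nw_n^2\alpha_n^2\le C\sum_nw_n^2\beta_n^2+C\sum_{n<n_0}\alpha_n^2,\tag{4.4}$$
with $C$ independent of the weight.

First take $w_n=2^{-n}$. By (4.4), local ellipticity and Rellich's theorem, the map
$$Q:\{u:\langle X\rangle^{-1}u\in L^2,\ Qu\in L^2\}\to L^2$$
has finite-dimensional kernel and closed range.

Next take $w_n=\min(1,2^{l-n})$ and let $l\to\infty$. This shows that every element of that kernel lies in $L^2$, so the kernel is $\ker H$. The closed-range estimate is the inequality of Theorem 2. ∎

## 5. Counting states at small mass

Fix $\epsilon$ and $a$. Put $Q^\mu=Q_\epsilon+\mu\Theta_a$ and $R=\mu^{-1/2}$. Define
$$A_R=RQ^\mu=RQ+R^{-1}\Theta_a,\qquad A_\infty=D+\theta\Big(\sum z_i\otimes a_i\Big)\ \text{ on }\mathcal K.$$
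The operator $A_\infty$ is essentially self-adjoint on $\mathcal D$. Fix a closed subgroup of $\Sigma$ and a character of it. Let $\mathcal H^\bullet$ and $\mathcal K^\bullet$ be the corresponding eigenspaces.

**Proposition 8.** Assume that $\mathcal H^\bullet$ reduces $(Q^\mu)^2$, and that on it, for small $\mu$,
$$(Q^\mu)^2\ge c(H+\mu^2|X|^2)-C\mu.\tag{5.1}$$
Assume that $\mathcal Z=\ker A_\infty\cap\mathcal K^\bullet$ is finite-dimensional. If $\tau_R\to0$ slowly enough, then for large $R$ the operator $A_R^2$ on $\mathcal H^\bullet$ has exactly $\dim\mathcal Z$ eigenvalues in $[0,\tau_R]$.

*Proof.* By (5.1) and local ellipticity the spectrum is discrete. Suppose that $u_R$ and $A_Ru_R$ are bounded in $\mathcal H$. We claim that
$$U_R^*u_R\rightharpoonup v\quad\Longrightarrow\quad U_R^*A_Ru_R\rightharpoonup A_\infty v.\tag{5.2}$$
To see this, test against $\zeta\in\mathcal D$, and choose a radial $\chi\in C_c^\infty$ equal to $1$ on a large ball. The vectors $RQ\chi_Ru_R$ are bounded, so Proposition 7(a) applies to $\chi_Ru_R$. The bounded matrix $\chi_RR^{-1}\Theta_a$ passes through $U_R$ by the same concentration as in (4.2). This gives (5.2).

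*Lower bound.* Let $\zeta\in\mathcal Z$ and $u_R=\mathrm i(A_R+\mathrm i)^{-1}U_R\zeta$. By (5.2) and (4.2), every weak limit point $v$ of $U_R^*u_R$ solves $(A_\infty+\mathrm i)v=\mathrm i\zeta$. So $v=\zeta$. Taking the real part of $\langle U_R\zeta,u_R\rangle$ gives
$$\langle U_R\zeta,(1+A_R^2)^{-1}U_R\zeta\rangle\to\|\zeta\|^2.$$
Thus the spectral measure of $U_R\zeta$ concentrates at $0$. Since $U_R$ is asymptotically isometric on $\mathcal Z$, there are at least $\dim\mathcal Z$ eigenvalues in $[0,\tau_R]$.

*Upper bound.* If there were more, we could choose unit vectors $u_R$ in this spectral subspace orthogonal to $U_R\mathcal Z$. By (5.1), $R\|Qu_R\|$ and $\||X/R|u_R\|$ are bounded. By Proposition 7(b), a weak limit point $v$ of $U_R^*u_R$ then has norm $1$. But $v\in\mathcal Z$ by (5.2), and $v\perp\mathcal Z$. This is impossible. ∎

## 6. Proof of Theorem 1(a)

Let $d=9$. We use the mass deformation of [BMN]. The protection of its vacua and its oscillator spectrum are known from [DSV]. We verify what we need for arbitrary $\mathfrak g$.

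### The algebra

Put $\Gamma=\gamma^{123}$, $m=(2,2,2,-1,\dots,-1)$ and $a_i=m_i\gamma^i\Gamma\epsilon$. Write $Q^\mu_\epsilon$ for the resulting supercharge. Let $\Sigma_0=\mathrm{Spin}(3)\times\mathrm{Spin}(6)$. The commutation rule in (2.2) holds for $Q^\mu_\epsilon$ and the generators of $\Sigma_0$.

For a set $\alpha$ of two or three indices, put $t_\alpha=\langle\epsilon,\gamma^\alpha\Gamma\epsilon\rangle$ and $m_\alpha=\sum_{i\in\alpha}m_i$. Products of $2$, $3$ or $6$ distinct gamma matrices are antisymmetric. Hence $t_{ij}=0$ unless $i,j\le3$ or $i,j\ge4$. For triples, $m_\alpha t_\alpha=0$ except that $m_{123}t_{123}=-6$.

The first and last terms of (2.3) are therefore $-2\sum_{i<j}m_it_{ij}\ell_{ij}$ and $12W_{123}$. The middle term is $-2\mathrm i\rho(\sum_i m_i\gamma^iT\gamma^i)$, where
$$T=\epsilon(\Gamma\epsilon)^{\mathsf T}-(\Gamma\epsilon)\epsilon^{\mathsf T}=\tfrac18\sum_{|\alpha|=2,3}t_\alpha\gamma^\alpha.$$
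Since $\sum m_i=0$, we have $\sum_im_i\gamma^i\gamma^\alpha\gamma^i=-2(-1)^{|\alpha|}m_\alpha\gamma^\alpha$. So the middle term equals $\frac{\mathrm i}2\sum_\alpha(-1)^{|\alpha|}m_\alpha t_\alpha\rho(\gamma^\alpha)$. Altogether,
$$(Q^\mu_\epsilon)^2=H_\mu+\mu\mathcal L_\epsilon,\qquad\mathcal L_\epsilon=-2\sum_{i<j}m_it_{ij}\mathcal L_{ij},\tag{6.1}$$
$$H_\mu=H+12\mu W+\mu^2\sum m_i^2|X_i|^2+3\mathrm i\mu\rho(\Gamma),\qquad W=W_{123}.$$
The operator $H_\mu$ commutes with $\Sigma_0$.

**Lemma 9.** We have $|W|\le C|F|^{3/2}$ pointwise, and $|W|\le C(H+1)$ as forms.

*Proof.* We use induction on $\dim\mathfrak g$. On a slice,
$$W(B+Y)=W(B')+O(|X||Y|^2).\tag{6.2}$$
By homogeneity, the first bound need only be checked near commuting points of the unit sphere. There $|Y|+|F(B')|\le C|F(X)|$ by (3.7). So it follows from (6.2) and the bound for $\mathfrak l'$.

For the second bound, use an invariant dyadic partition of unity. Its localization error is at most $C\|u\|^2$, and bounded regions are harmless. So we may assume that $u$ is supported in $RK$ with $R$ large, where either $K\subset\{F\ne0\}$ or $K$ is as in Proposition 6.

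In the first case $|F|\ge cR^2$, and (2.1) gives $\||F|u\|\le C\|Qu\|$. This suffices.

In the second case write $u=J\phi+P^\perp u$ with $\phi=J^*u$. By (2.1) and (3.2), $\||F|P^\perp u\|\le C\|u\|_Q$, so the pointwise bound controls $P^\perp u$. By (6.2), the induction hypothesis and (3.2),
$$\int|W||J\phi|^2\le\int|W(B')||\phi|^2+C\|\phi\|^2\le C\|u\|_Q^2.\qquad∎$$

The first bound shows that, for $\mu>0$, the operators $H_\mu$ have compact resolvent and a common form domain. Their eigenvalues depend continuously on $\mu$. Their eigenfunctions decay rapidly, with all derivatives, since the potential is polynomial and confining. The second bound gives (5.1) on the $\Sigma_0$-invariant vectors.

**Lemma 10.** The spectrum of $H_\mu$ lies in $\{0\}\cup[\mu,\infty)$, and its kernel consists of $\Sigma_0$-invariant vectors. Consequently $\dim\ker H_\mu$ is independent of $\mu>0$.

*Proof.* Let $i,j\le3$ or $i,j\ge4$, with $i\neq j$. Average (6.1) over an orthonormal basis of either eigenspace of the symmetric involution $\gamma^{ij}\Gamma$. Only $t_{ij}=\pm1$ survives, so
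$$H_\mu\ge2\mu|m_i|\,|\mathcal L_{ij}|.\tag{6.3}$$
The eigenvalues of $\mathcal L_{ij}$ lie in $\frac12\mathbb Z$. Hence a unit eigenvector $u$ with eigenvalue $\lambda<\mu$ is $\Sigma_0$-invariant.

Choose $\epsilon$ to be a joint eigenvector of the commuting involutions $\gamma^\alpha\Gamma$, for $\alpha=12,45,67,89$. Then $\gamma^\alpha\epsilon=-t_\alpha\Gamma\epsilon$ for these four pairs, and all other $t_{ij}$ vanish. Since $2-1-1-1=-1$, (2.2) gives $[\mathcal L_\epsilon,Q^\mu_\epsilon]=\mathrm iQ^\mu_{\Gamma\epsilon}$.

Put $v=Q_\epsilon^\mu u$. Then
$$\|v\|^2=\|\mathcal L_\epsilon v\|^2=\lambda,\qquad(Q^\mu_\epsilon)^2v=\lambda v,\qquad\mathcal L_{12}^2v=\tfrac14v.$$
By (6.3) and (6.1),
$$2\mu\|v\|^2\le\langle v,H_\mu v\rangle\le(\lambda+\mu)\|v\|^2.$$
So $v=0$ and $\lambda=0$. ∎

**Lemma 11.** The dimension of $\ker H_\mu$ is the number of $G$-conjugacy classes of homomorphisms $\mathfrak{su}(2)\to\mathfrak g$.

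*Proof.* Put $X=\mu x$ and $\hbar=\mu^{-3}$. Then
$$\mu^{-1}H_\mu=-\hbar\Delta+\hbar^{-1}V(x)+2\mathrm i\rho(\hat x+\tfrac32\Gamma),$$
$$V=\sum_{\text{cyclic}}|[x_1,x_2]+2x_3|^2+\sum_{i<j,\ j\ge4}|[x_i,x_j]|^2+\sum_{j\ge4}|x_j|^2.$$
The zeros of $V$ correspond to the homomorphisms $\mathfrak{su}(2)\to\mathfrak g$. At a zero, $\operatorname{ad}x_i=2\mathrm i\Lambda_i$ for $i\le3$, where the $\Lambda_i$ are standard spin matrices. Consider a summand of spin $j$ in $\mathfrak g_{\mathbb C}$.

*Bosons.* The six fields $x_4,\dots,x_9$ have frequency $\sqrt{4j(j+1)+1}=2j+1$. The linearization of the three cyclic expressions is $2(1+\Lambda\cdot s)$, where $s$ has spin $1$. It gives frequency $2j+2$ with multiplicity $2j+3$. For $j>0$ it also gives frequency $2j$ with multiplicity $2j-1$, and $2j+1$ zero modes.

These zero modes are exactly the directions tangent to the orbit. So the zero set, which is compact, is a finite union of nondegenerate orbits. The bosonic ground energy of the summand is
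$$6(2j+1)^2+(2j+2)(2j+3)+2j(2j-1)=8(2j+1)^2+4.$$

*Fermions.* Let $\sigma_3=-\mathrm i\gamma^{12}$, and define $\sigma_1,\sigma_2$ cyclically. These form eight copies of the Pauli matrices, and
$$\hat x+\tfrac32\Gamma=\Gamma(\tfrac32+2\Lambda\cdot\sigma).$$
This operator is invertible. The fermionic ground energy of the summand is
$$-4\big[(2j+\tfrac32)(2j+2)+(2j+\tfrac12)2j\big]=-8(2j+1)^2-4.$$
Thus the oscillator normal to each orbit has a one-dimensional ground space, of energy zero.

*Gauge invariance.* The stabilizer of $x$ may be disconnected, and we must check that it fixes this line. It clearly fixes the Gaussian. The fermionic line is a tensor product over the real irreducible $\mathfrak{su}(2)$-summands of $\mathfrak g$. Each factor is a one-dimensional representation of $\mathrm{Spin}(6)$, so it is trivial and hence even.

The commutant of $\mathfrak{su}(2)$ in $O(\mathfrak g)$ is a product of groups $Sp(k)$ and $O(k)$. The former have no nontrivial characters. The latter are generated by maps equal to $-1$ on one irreducible summand and $1$ on its complement. Such a map acts by the parity of one factor, hence trivially. So the whole commutant fixes the line.

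*Passage to the limit.* Near an orbit, an element of $\mathcal H$ is a stabilizer-equivariant function of the normal variable $y$. Its orbit derivatives are given by the bounded matrices $\rho(\operatorname{ad}\xi)$. Hence
$$|\nabla u|^2=(1+O(|y|))|\nabla_yu|^2+O(|u|^2).$$
The usual harmonic approximation [Si2] now applies. Localize at distance $\hbar^{2/5}$ from the orbits. The localization and Taylor errors are $O(\hbar^{1/5})$, and outside these tubes the potential is at least $c\hbar^{-1/5}$. By min–max, the eigenvalues of $\mu^{-1}H_\mu$ converge to those of the direct sum of the invariant normal oscillators.

So exactly one eigenvalue per orbit tends to $0$ as $\mu\to\infty$. By Lemma 10, these eigenvalues are exactly zero. ∎

### The count

Apply Proposition 8 to the $\Sigma_0$-invariant vectors. By Lemma 4, $\Sigma_0$ acts trivially on each $\ker H_{\mathfrak l'}$. On the invariant part of $\mathcal K_{\mathfrak l}$, the operator $A_\infty^2$ is therefore the operator $H_1$ of the abelian algebra $\mathfrak z$. By the case $j=0$ above, the kernel of $H_1$ is a line fixed by $O(\mathfrak z)$ and $\Sigma_0$. With Lemmas 10 and 11 this gives
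$$\#\big(\operatorname{Hom}(\mathfrak{su}(2),\mathfrak g)/G\big)=\sum_{[\mathfrak l]}\dim(\ker H_{\mathfrak l'})^N.\tag{6.4}$$

Let $n(\mathfrak l',N)$ be the number of $N$-classes of homomorphisms $\mathfrak{su}(2)\to\mathfrak l'$ with zero centralizer. Given a homomorphism into $\mathfrak g$, choose a maximal abelian subalgebra $\mathfrak z$ of its centralizer, and let $\mathfrak l$ be the centralizer of $\mathfrak z$. Then $\mathfrak z$ is the centre of $\mathfrak l$, and the homomorphism maps into $\mathfrak l'$ with zero centralizer there.

Conversely, every such pair arises in this way. The choice of $\mathfrak z$ is unique up to conjugations that fix the homomorphism. This is the Bala–Carter decomposition, and it gives
$$\#\big(\operatorname{Hom}(\mathfrak{su}(2),\mathfrak g)/G\big)=\sum_{[\mathfrak l]}n(\mathfrak l',N).\tag{6.5}$$

Now use induction on $\dim\mathfrak g$, for all allowed groups $G$ at once. The terms of (6.4) and (6.5) with $\mathfrak l'=0$ both equal $1$. The other terms with $\mathfrak l\ne\mathfrak g$ agree by the induction hypothesis, applied to the image of $N$ in $\operatorname{Aut}\mathfrak l'$. So the terms with $\mathfrak l=\mathfrak g$ agree too. This proves Theorem 1(a). ∎

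## 7. Proof of Theorem 1(b)

Let $d=2k+1$ with $k=1$ or $2$, and let $\Gamma$ again be the complex structure of $\mathbb S$. We use a deformation related to those of [MNS, KP], chosen so that it has no cubic term.

Choose $\epsilon$ with $\gamma^{2j-1,2j}\epsilon=\Gamma\epsilon$ for $j\le k$. Then $\gamma^d\epsilon=\pm\epsilon$. Put $m=(-1,\dots,-1,2)$ and $a_i=m_i\gamma^i\Gamma\epsilon$. By (2.2), $Q^\mu$ commutes with the circle generator
$$\mathcal L=\sum_{j\le k}\mathcal L_{2j-1,2j}+\tfrac{\mathrm ik}2\rho(\Gamma).$$

The number $\langle\epsilon,\gamma^\alpha\Gamma\epsilon\rangle$ vanishes unless $\gamma^\alpha$ commutes with every $\gamma^{2j-1,2j}$. The only such triples are $\alpha=\{2j-1,2j,d\}$, and they have $\sum_{i\in\alpha}m_i=0$. So the cubic term of (2.3) vanishes, and
$$(Q^\mu)^2=H+\mu^2\sum m_i^2|X_i|^2-2\mu\sum_j\ell_{2j-1,2j}-\mu\sum_im_i\,\sigma(\gamma^i\epsilon),\tag{7.1}$$
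where $\sigma(u)=\mathrm i\sum_{t\in\mathfrak g}\theta(t\otimes u)\theta(t\otimes\Gamma u)$.

On an eigenspace $\{\mathcal L=\kappa\}$, the sum $\sum_j\ell_{2j-1,2j}$ acts as a constant matrix. So (5.1) holds there and the spectrum is discrete. Let $\operatorname{ind}_\kappa$ be the number of even zero modes of $Q^\mu$ in this eigenspace minus the number of odd ones. Nonzero eigenvalues of $(Q^\mu)^2$ have equal even and odd multiplicities.

**Deformation to zero coupling.** After the substitution $X=\mu^{-1/2}x$, the operator $\mu^{-1}(Q^\mu)^2$ on this eigenspace becomes
$$-\Delta+\sum m_i^2|x_i|^2+g^2|F|^2+2\mathrm ig\rho(\hat x)+C_\kappa,\qquad g=\mu^{-3/2},$$
with a constant matrix $C_\kappa$. Its even and odd eigenvalues are continuous for $g\in[0,\infty)$. At $g=0$ this follows from min–max: use compactly supported trial functions for the upper bound, and drop $g^2|F|^2$ for the lower bound. So $\operatorname{ind}_\kappa$ is independent of $\mu$ and can be computed with the bracket set to zero.

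**The free kernel.** Consider (7.1) for the abelian algebra $\mathbb R$, with $\mu=1$. The space $\mathbb S$ is the sum of the complex lines through $\epsilon$, through $\gamma^{2j-1}\epsilon$ for $j\le k$, and, if $d=5$, through $\gamma^{13}\epsilon$. Call the corresponding commuting involutions $\sigma_0$, $\sigma_j$ and $\sigma_*$. Writing $\ell_j=\ell_{2j-1,2j}$, we have
$$(Q^1)^2=\sum_{j\le k}\big(p_{2j-1}^2+p_{2j}^2+x_{2j-1}^2+x_{2j}^2-2\ell_j+2\sigma_j\big)+\big(p_d^2+4x_d^2-2\sigma_0\big),$$
$$\mathcal L=\sum_{j\le k}(\ell_j-\tfrac12\sigma_j)-\sigma_*.$$
The term $\sigma_*$ is absent for $d=3$.

The kernel has $\sigma_j=-1$ and $\sigma_0=1$. It lies in the lowest Landau level of each plane, where $\ell_j=0,1,2,\dots$. For $d=3$ this gives $\mathcal L\ge\frac12$ on the kernel.

For $d=5$ it gives $\mathcal L\ge0$, with equality on a single line: the Gaussian with $\sigma_*=1$. The parity of that line is $e^{\pi\rho(\gamma^{12})}=\sigma_0\sigma_1\sigma_2\sigma_*=1$.

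For an abelian algebra $V\ne0$ we take tensor powers. The part of the free kernel with $\mathcal L\le0$ is then zero for $d=3$. For $d=5$ it is one even line at $\mathcal L=0$. Reflections fix this line, so all of $O(V)$ does. Taking $V=\mathfrak g$ gives
$$\operatorname{ind}_\kappa=\delta_{d,5}\,\delta_{\kappa,0}\qquad(\kappa\le0).$$

**The count at small mass.** By induction, $\ker H_{\mathfrak l'}=0$ for every proper Levi subalgebra with $\mathfrak l'\ne0$. So $\mathcal K=\mathcal K_{\mathfrak t}\oplus\ker H$, where $\mathfrak t$ is a Cartan subalgebra.

Apply Proposition 8 to the even and odd parts of $\{\mathcal L=\kappa\}$, with $\kappa\le0$. By the computation above with $V=\mathfrak t$, the summand $\mathcal K_{\mathfrak t}$ already contributes $\delta_{d,5}\delta_{\kappa,0}$ to the index. So $\ker H\cap\{\mathcal L=\kappa\}$ has equal even and odd dimensions. By Lemma 4 it is zero.

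For $\kappa\ge0$, replace $m$ by $-m$. In the free kernel this reverses the signs of all $\ell_j$ and all the involutions $\sigma$. It therefore reverses $\mathcal L$, and it preserves the parity of the distinguished line for $d=5$. The same argument applies. Hence $\ker H=0$. ∎

## 8. Proof of Theorem 3

Put $a=p/(p+2)$, $b=1+a<2$ and $\beta=b\pi/4<\pi/2$. In polar coordinates $(r,\varphi)$, the conformal map
$$s+\mathrm in=(x+\mathrm iy)^b/b$$
sends the sector $0<\varphi<\pi/4$ onto the wedge $0<n<s\tan\beta$. It satisfies $ds\,dn=r^{2a}\,dx\,dy$.

On this sector $\frac12\sin2\varphi\le\frac1b\sin b\varphi$. Since $2a+bp=2p$, it follows that
$$|xy|^p=r^{2a}\big(\tfrac12r^b\sin2\varphi\big)^p\le r^{2a}n^p.$$

Let $h$ be the positive even ground state of $-\partial_n^2+|n|^p$. Put $u=h(n)\chi^0(s/R)$ on the sector, and extend it to the plane by reflections. This function is Lipschitz and compactly supported. Since $h'^2+(n^p-\gamma_p)h^2=(hh')'$ and $h'(0)=0$, the quadratic form of $L_p(\gamma_p)$ at $u$ is at most
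$$8\int_0^\infty(hh')(s\tan\beta)\,\chi^0(s/R)^2\,ds+O(R^{-1})\ \longrightarrow\ -4h(0)^2\cot\beta<0.$$
The negative spectrum of $L_p(\gamma_p)$ is discrete [BEKT, Theorem 3.2]. So there is a negative eigenvalue.

For $p=\infty$, the function $\psi=\cos(\pi xy/2)$ is positive on $\{|xy|<1\}$ and solves $-\Delta\psi=\frac{\pi^2}4(x^2+y^2)\psi$. Hence, for every test function $u$,
$$\int\Big(|\nabla u|^2-\tfrac{\pi^2}4(x^2+y^2)|u|^2\Big)=\int\psi^2|\nabla(u/\psi)|^2\ge0.\qquad∎$$
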